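# The massive modular Hamiltonian of a double cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We diagonalize the vacuum modular operator of a double cone for the free Klein–Gordon and Dirac fields, for every mass $m>0$ and in every dimension. In each partial wave the eigenfunctions solve a $2\times2$ linear differential equation whose coefficients are given by one uniquely characterized Painlevé V transcendent. We prove completeness and compute the high-energy expansion. It follows that the modular generator is nonlocal for every $m>0$, and that Fredenhagen's conjecture on its pseudodifferential nature fails for the standard symbol classes.

## 1. Introduction and results

### 1.1 Previous work

The vacuum modular group is known for wedges [BW] and, for massless free fields, for double cones [HL, Hi]. The massless generators were computed by Longo and Morsella [LM] and by La Piana and Morsella [LPM], who name the massive double cone as the open problem motivating their work. For $m>0$ the best results were the following.

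* **In $3+1$ dimensions** there are an implicit operator formula [FG], upper bounds [Be], and numerical work [BCM]. The numerics suggest that the block $M$ of the scalar generator, defined below, depends on mass and angular momentum but is at least close to a multiplication operator.
* **In $1+1$ dimensions** Painlevé V governs the entropies [CFH, CH] and enters differential equations for the eigenfunctions [ACHP]. A small-mass expansion is known for fermions [CFM]. Recently Arias and Fondevila [AF] constructed the eigenfunctions of the scalar field on an interval, using a Riemann–Hilbert problem in the rapidity plane. They outline a completeness proof and derive nonlocal terms by a formal WKB expansion.
* **Fredenhagen's conjecture** says that the massive and massless generators differ by a pseudodifferential operator of order zero; see [SW, Sa, BM]. A version was announced in the preprint [BM], but the later literature treats the massive generator as unknown.

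We solve the problem in all dimensions, for both fields, by a method different from that of [AF].

### 1.2 Setting

Let $B\subset\mathbb R^d$, $d\ge1$, be the open ball of radius $R$ about the origin. Put
$$r=|\mathbf x|,\qquad \omega=\sqrt{\mathbf p^2+m^2},\qquad \mu(r)=\pi(R^2-r^2)/R .$$
The modular operator of the field algebra of the double cone over $B$ is the second quantization of a one-particle operator $\Delta$ [EO, Fo]. We write $K=-\log\Delta$. The operator $\Delta$ is defined by the closure of the following quadratic forms, where $f,g$ are smooth and compactly supported in $B$.

* **Klein–Gordon.** The space is $L^2(d\mathbf p/2\omega)$, and $\|\Delta^{1/2}(\hat g+i\omega\hat f)\|=\|\hat g-i\omega \hat f\|$.
* **Dirac.** Let $h=\boldsymbol\alpha\cdot\mathbf p+\beta m$, with positive and negative spectral projections $P_\pm$. The particle space is $P_+L^2$ and the antiparticle space is the conjugate of $P_-L^2$. On them $\|\Delta^{1/2}P_\pm f\|=\|P_\mp f\|$. For a Majorana field one keeps only $P_+L^2$.

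Let $Y$ be a homogeneous harmonic polynomial of degree $\ell$, normalized in $L^2(S^{d-1})$, and put $\nu=\ell+d/2-1$. In the Dirac case $Y$ is spinor valued, with $\boldsymbol\alpha\cdot\nabla Y=0$ and $\beta Y=\epsilon Y$, $\epsilon=\pm1$. As $Y$ runs through orthonormal bases, the one-particle space is the orthogonal sum of the following partial waves. For spinors this is the Fischer decomposition [DSS].

| field | vectors | $(a,b)$ |
|---|---|---|
| Klein–Gordon | $F(\omega)Y(\mathbf p)$ | $(\nu+1,\ \nu)$ |
| Dirac, $\epsilon=\pm1$ | $F(\omega)P_\pm Y(\mathbf p)$ | $(\nu+1,\ \nu+1)$ |
| Dirac, $\epsilon=\mp1$ | $F(\omega)P_\pm Y(\mathbf p)$ | $(\nu+2,\ \nu)$ |

In all cases $a>0$ and $b>-1$, and the squared norm is $\frac12\int_m^\infty|F|^2w\,dE$, where
$$w(E)=|E-m|^{a-1}|E+m|^{b}.$$
We identify the partial wave with $L^2((m,\infty),dE)$ through $\xi=\sqrt{w/2}\,F$. Throughout,
$$c=a+b+1,\qquad \kappa=a-b,\qquad \sigma=(a+b)/2 .$$

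### 1.3 Results

A dot denotes $x\,d/dx$. For $s\in\mathbb R$ put $D(u)=\kappa\tanh u-2s\operatorname{sech}u$.

**Theorem 1 (the transcendent).** *The equation*
$$\ddot u=x\cosh u\,(x\sinh u-c)+D(u)D'(u)\tag{1}$$
*has exactly one real solution $u=u_s(x)$ on $(0,\infty)$ with $x\sinh u\to c$ as $x\to0$.*

In the variable $(\sinh u+i)/(\sinh u-i)$, equation (1) is Painlevé V with parameters $\big(\tfrac18(\kappa+2is)^2,\,-\tfrac18(\kappa-2is)^2,\,2ic,\,2\big)$.

Evaluate $u_s$ at $x=2mR$, abbreviate $\mathrm{sh}=\sinh u$ and $\mathrm{ch}=\cosh u$, and set
$$U=\tfrac12(\dot u+x\,\mathrm{ch}+D),\qquad W=\tfrac12(\dot u+x\,\mathrm{ch}-D),\tag{2}$$
$$J=\begin{pmatrix}\mathrm{sh}&\mathrm{ch}\\-\mathrm{ch}&-\mathrm{sh}\end{pmatrix},\qquad A_+=\begin{pmatrix}0&U\\0&-a\end{pmatrix},\qquad A_-=\begin{pmatrix}-b&0\\W&0\end{pmatrix}.\tag{3}$$
Let $G=(G_1,G_2)^T$ be the solution of
$$\frac{dG}{dE}=\Big(RJ+\frac{A_+}{E-m}+\frac{A_-}{E+m}\Big)G\tag{4}$$
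that is holomorphic at $E=m$ with $G(m)=(1,0)^T$.

**Theorem 2 (the modular Hamiltonian).** *There are $N_s>0$ and $\vartheta_s\in\mathbb R$ such that $\psi_s=N_s\sqrt w\,(aG_1+UG_2)$ satisfies*
$$\psi_s(E)=\sqrt{\frac2{\pi E}}\,\Big(\cos(RE-s\log E+\vartheta_s)+O(E^{-1})\Big),\qquad E\to\infty .$$
*The map $(\mathcal U\xi)(s)=\int_m^\infty\psi_s(E)\xi(E)\,dE$ extends to a unitary from the partial wave onto $L^2(\mathbb R,ds)$, and*
$$\mathcal UK\mathcal U^*=2\pi s .$$

Thus $K$ has the kernel $\int 2\pi s\,\psi_s(E)\psi_s(E')\,ds$, and $\Delta^{it}$ has the kernel $\int e^{-2\pi ist}\psi_s(E)\psi_s(E')\,ds$. This also gives the massive versions of the relative entropies of localized excitations in [LM, LPM], since these are expectation values of $K$.

For the position-space results, define the Klein–Gordon form $\langle g_1,Mg_2\rangle=2\langle\hat g_1,K\hat g_2\rangle$. Up to sign, $M$ is the block of the modular generator on Cauchy data called $M_-$ in [BCM]. For $m=0$ it is multiplication by $\mu$ [LM].

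For the Dirac field the generator on Cauchy data is $L=\log\frac{C}{1-C}$, where $C$ is the compression of $P_+$ to $L^2(B)$. Put $L_{\rm loc}=\frac12(\mu h+h\mu)$. For $m=0$, $L=L_{\rm loc}$ [LPM].

For $\chi\in C_c^\infty(0,R)$ define
$$g_\Lambda=e^{i\Lambda r}r^{(1-d)/2}\chi(r)\,Y(\mathbf x/r),\qquad f_\Lambda=2^{-1/2}(1+\boldsymbol\alpha\cdot\mathbf x/r)\,g_\Lambda ,$$
the latter with spinor-valued $Y$. Put
$$I_1=\int\mu|\chi|^2dr,\qquad I_2=\int\sqrt{2\pi m\mu/R}\;|\chi|^2dr .$$

**Theorem 3 (high energy).** *For fixed $m>0$ and $Y$, as $\Lambda\to+\infty$,*
$$\langle g_\Lambda,Mg_\Lambda\rangle=I_1+\frac{mI_1}{\Lambda}-\frac{\nu I_2}{\Lambda^{3/2}}+o(\Lambda^{-3/2}),\tag{5}$$
$$\langle f_{\pm\Lambda},(L-L_{\rm loc})f_{\pm\Lambda}\rangle=\pm\Big(mI_1-\Big(\nu+\frac{1\mp\epsilon}2\Big)\frac{I_2}{\Lambda^{1/2}}\Big)+o(\Lambda^{-1/2}).\tag{6}$$

For $d=1$, where $\nu=\mp\frac12$, the two corrections in (5) agree, including coefficients, with the logarithmic term and the mirror cusp found formally in [AF].

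Call an operator $q(\mathbf x,-i\nabla)$ *pseudodifferential of order $n$* if, for some $\rho\in(\frac12,1]$, it satisfies $|\partial_{\mathbf p}^\gamma q|\le C_\gamma(1+|\mathbf p|)^{n-\rho|\gamma|}$ locally uniformly in $\mathbf x\in B$. This includes the classes $S^n_{1,0}$ and $S^n_{1,1}$.

**Corollary 4.** *Let $m>0$.*

1. *$M$ and $L$ are nonlocal in every partial wave: they have nonzero matrix elements between data with disjoint supports. In particular, $M$ is not a multiplication operator.*
2. *The radial form of $M$ determines both $m$ and $\ell$.*
3. *For $d\ge2$, $M$ is not pseudodifferential of any order, and $L-L_{\rm loc}$ is not pseudodifferential of order zero.*

So the leading term in each partial wave is the massless one, as conjectured, but Fredenhagen's conjecture is false in these classes. We make no claim about classes with $\rho\le\frac12$.

**Method.** Section 2 reduces each partial wave to a space of entire functions of the energy. This is a one-particle form of Borchers' timelike tube theorem. Sections 3 and 5 adapt to this space the classical derivation of isomonodromy equations from a weight with rational logarithmic derivative [JM, Ma]; compare [CK]. Completeness, in Section 4, comes from multiplying the indefinite weight of the eigenvalue problem by $E-m$, which makes it positive.

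## 2. Reduction to one variable

Let $\mathcal D$ be the space of functions $F(E)=\int f(t)e^{iEt}dt$ with $f\in C_c^\infty(-R,R)$. Let $\mathcal P^\theta$ be the Hilbert space of entire functions of exponential type at most $R$ with $\int_{\mathbb R}|F|^2(1+E^2)^\theta dE<\infty$. These are the Fourier transforms of the $H^\theta$ distributions supported in $[-R,R]$. We use the following standard facts.

* $\mathcal D$ is dense in $\mathcal P^\theta$ (dilate and mollify). Differentiation preserves both spaces. Bounded subsets of $\mathcal P^\theta$ are normal families.
* If $F(z)=0$, division by $E-z$ takes $F\in\mathcal P^\theta$ into $\mathcal P^{\theta+1}$, and $F\in\mathcal D$ into $\mathcal D$.
* For $a',b'>-1$, the integral $\int_{|E|>m}|F|^2|E-m|^{a'}|E+m|^{b'}dE$ is an equivalent squared norm on $\mathcal P^{(a'+b')/2}$. Indeed, it controls the norm up to a compact term and vanishes only for $F=0$.

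Write $\|F\|_\pm^2=\int_{\pm E>m}|F|^2w\,dE$. Let $\mathcal K$ be $\mathcal P^{\sigma-1/2}$ with squared norm $\|F\|_+^2+\|F\|_-^2$, and let $\iota:\mathcal K\to L^2((m,\infty),w\,dE)$ be restriction. This map is injective. Its range is dense, because a distribution whose Fourier transform lives on a half-line cannot vanish on an interval unless it is zero.

**Lemma 5.** *In each partial wave, $\Delta$ is the operator of the closed form $\iota F\mapsto\|F\|_-^2$, $F\in\mathcal K$.*

*Proof.* By the Hecke–Bochner formula and the Paley–Wiener theorem, $\varphi(|\mathbf p|)Y(\mathbf p)$ is the Fourier transform of a function in $C_c^\infty(B)$ exactly when $\varphi$ is an even element of $\mathcal D$. The substitution $p^2=E^2-m^2$ is a bijection of the even elements of $\mathcal D$. Partial-wave projections preserve $C_c^\infty(B)$ and are orthogonal for both norms in Section 1.2.

For Klein–Gordon data in one partial wave, write $\hat g+iE\hat f=F(E)Y$ on the mass shell. Then $F$ ranges over $\mathcal D$, and $\|\hat g\pm i\omega\hat f\|^2=\frac12\|F\|_\pm^2$.

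For the Dirac field, write $F=F_0+EF_1$ with $F_0,F_1$ even. Then
$$F(h)Y=(F_0+\epsilon mF_1)Y+F_1\,\boldsymbol\alpha\cdot\mathbf p\,Y .$$
Since $\boldsymbol\alpha\cdot\mathbf p\,Y$ is harmonic, the data in this sector are exactly the $F(h)Y$ with $F\in\mathcal D$. Moreover $|P_\pm Y|^2=\frac12(1\pm\epsilon m/\omega)|Y|^2$, so
$$\|P_\pm F(h)Y\|^2=\tfrac12\int_{\pm E>m}|F|^2\,|E+\epsilon m|\,|E^2-m^2|^\nu dE .$$
This proves the claim for $P_+$. The reflection $E\to-E$ gives it for $P_-$. ∎

Put $C=\iota^*\iota$; for the Dirac field this is the compression introduced above. Both $C$ and $1-C$ are injective. Lemma 5 says that $(1+\Delta)^{-1}=\iota\iota^*$. With the polar decomposition $\iota=\mathcal VC^{1/2}$, where $\mathcal V$ is unitary, we get
$$K=\mathcal V\,\log\frac C{1-C}\;\mathcal V^*.\tag{7}$$

## 3. A differential equation in the energy

Let $|\operatorname{Im}s|<\frac12$ and $\lambda=e^{2\pi s}$. Define
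$$v(E)=|E-m|^a|E+m|^b\,(1_{E>m}+\lambda1_{E<-m}),\qquad [F,G]=\int FG\,v\,dE .$$
This symmetric bilinear form is bounded on $\mathcal P^\sigma$. Its sesquilinear version becomes coercive after multiplication by $e^{-\pi s}$. By the Lax–Milgram lemma there is a unique $k(\cdot,z)\in\mathcal P^\sigma$ with $[F,k(\cdot,z)]=F(z)$ for all $F\in\mathcal P^\sigma$. The kernel $k$ is symmetric and holomorphic in $s$. For real $s$ and real arguments it is real and positive definite.

Define
$$\mathcal N_j=\{G\in\mathcal P^{\sigma-j}:[F,G]=0\text{ for all }F\in\mathcal D\}.$$
Then $\mathcal N_0=0$ and $E\,\mathcal N_j\subset\mathcal N_{j+1}$.

**Lemma 6.** *The space $\mathcal N_1$ has dimension two. If $G_1,G_2$ is a basis of it, the functions $E^iG_l$ with $0\le i<j$ form a basis of $\mathcal N_j$. The vector $G=(G_1,G_2)^T$ satisfies an equation of the form (4), for some constant matrices $J,A_\pm$.*

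*Proof.* Let $\Pi$ be a polynomial with $j$ simple roots $z_i$. The space $\Pi\mathcal P^\sigma$ has codimension $j$ in $\mathcal P^{\sigma-j}$. If $X\in\mathcal P^\sigma$ and $\Pi X\in\mathcal N_j$, then $[\cdot,X]$ vanishes on $\Pi\mathcal D$. Hence $X$ lies in the span of the $k(\cdot,z_i)$, and $\dim\mathcal N_j\le2j$.

The nonzero functions $(E-z)k(E,z)$ belong to $\mathcal N_1$. They are not all proportional, since otherwise they would vanish at every $z$. So $\dim\mathcal N_1=2$.

If $\sum_{i\le n}E^iX_i=0$ with $X_i\in\mathcal N_1$, then $X_n\in\mathcal P^\sigma$, hence $X_n=0$. This proves the statement about bases.

Finally, $((E^2-m^2)v)'=\Theta v$ with $\Theta$ a polynomial. There are no boundary terms because $a,b>-1$. Therefore
$$[F,(E^2-m^2)G_l']=-[(E^2-m^2)F'+\Theta F,\;G_l]=0 .$$
So $(E^2-m^2)G_l'\in\mathcal N_3$, which gives the equation. ∎

For $G\in\mathcal N_j$ and $z\notin(-\infty,-m]\cup[m,\infty)$, define $\mathcal CG(z)$ by
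$$F(z)\,\mathcal CG(z)=\frac1{2\pi i}\int\frac{F(E)G(E)v(E)}{E-z}\,dE\qquad(F\in\mathcal D).\tag{8}$$
This is consistent because the right side vanishes whenever $F(z)=0$.

**Lemma 7.** *The matrix $J$ has eigenvalues $\pm i$, and*
$$\operatorname{tr}A_+=-a,\qquad\operatorname{tr}A_-=-b,\qquad\operatorname{tr}J(A_++A_-)=2s.\tag{9}$$
*There is a basis $G=(G^+,G^-)^T$ of $\mathcal N_1$ with $G^\pm=O(|E|^{-\sigma\pm\operatorname{Im}s})$ as $|E|\to\infty$ on the real axis, and*
$$G^\pm(E)=e^{\pm iRE}E^{-\sigma\mp is}+O(E^{-\sigma-1+|\operatorname{Im}s|}),\qquad E\to+\infty.\tag{10}$$
*In this basis*
$$\det(G,\mathcal CG)=-1,\qquad k(E,z)=\frac{\det(G(E),G(z))}{2\pi i\,(E-z)}.\tag{11}$$

*Proof. Second solutions.* Start with any basis. From (8) we have $\mathcal C(EG)=z\,\mathcal CG$, and integration by parts gives
$$((z^2-m^2)\,\mathcal CG)'=\mathcal C\big((E^2-m^2)G'+\Theta G\big).$$
Hence the functions $H_\pm=(z-m)^{-a}(z+m)^{-b}\mathcal CG$, taken with principal branches on $\pm\operatorname{Im}z>0$, solve the same equation as $G$. They are nonzero, because $\mathcal CG$ has connected domain and a nonzero jump.

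Continue $H_\pm$ to the logarithmic cover of $|z|>m$. The Plemelj formula on the two half-lines gives
$$G(z)=H_+(z)-H_-(z),\qquad \lambda G(z)=e^{2\pi i\sigma}H_+(z)-e^{-2\pi i\sigma}H_-(e^{-2\pi i}z).\tag{12}$$

Let $R'<R$. In (8) take $F$ to be the transform of $\eta(t)e^{-it\operatorname{Re}z}$, where $0\ne\eta\ge0$ is even and supported in $R'<|t|<R$. This gives, for some $n$,
$$|H_\pm(z)|\le \mathrm{const}\,|z|^ne^{-R'|\operatorname{Im}z|},\qquad \pm\operatorname{Im}z\ge1.\tag{13}$$
By Gronwall's inequality on the imaginary axis, $RJ$ has eigenvalues $\tau_\pm$ with $\pm\operatorname{Im}\tau_\pm\ge R$. In particular they are distinct.

*Asymptotics.* We use the classical theory of a rank-one irregular singularity [Ol, Ch. 7; Wa]. There are formal solutions $e^{\tau_\pm z}z^{\rho_\pm}(\mathbf h_\pm+O(1/z))$. Here $\mathbf h_\pm$ are eigenvectors of $J$, and $\rho_\pm$ are the diagonal entries of $A_++A_-$ in that eigenbasis. A solution that is recessive in a half-plane has its expansion in the concentric open sector of angle $3\pi$.

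By (13), $H_\pm$ are the recessive solutions. Their decay along all rays of the upper, respectively lower, half-plane forces $\operatorname{Re}\tau_\pm=0$. Their expansions therefore hold for $|\arg z\mp\pi/2|<3\pi/2$. Since $G$ has type at most $R$, the first identity in (12) gives $\tau_\pm=\pm iR$.

Comparing the dominant terms of the two identities in (12) on the imaginary axis gives $\lambda=e^{\pm2\pi i(\sigma+\rho_\pm)}$. Hence
$$\rho_\pm=-\sigma\mp is-j_\pm,\qquad j_\pm\in\mathbb Z .$$
Change basis so that $\mathbf h_+=(1,0)^T$ and $\mathbf h_-=(0,-1)^T$. By (12), the expansions describe $G$ at both ends of the real axis. The condition $G^\pm\in\mathcal P^{\sigma-1}$ forces $j_\pm\ge0$. If $j_+\ge1$, then $G^+\in\mathcal P^\sigma$, contradicting $\mathcal N_0=0$. The same argument applies to $j_-$. This proves the asymptotic statements and the last identity in (9).

*The determinant.* Put $\mathcal W=\det(G,\mathcal CG)$. By (8),
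$$F(z)\mathcal W(z)=\frac1{2\pi i}\int F(E)\,\frac{\det(G(z),G(E))}{E-z}\,v(E)\,dE,$$
so $\mathcal W$ is entire. Also $\mathcal W=(z-m)^a(z+m)^b\det(H_+,H_-)$, which tends to $-1$ as $z\to+\infty$. By Liouville's formula, $\mathcal W$ is a multiple of $(z-m)^{a+\operatorname{tr}A_+}(z+m)^{b+\operatorname{tr}A_-}$. Both exponents must therefore vanish, and $\mathcal W=-1$. The last displayed formula now identifies $k$. ∎

## 4. The spectral resolution

Consider the bilinear form
$$\{F,G\}=\int\frac{FG\,v}{E-m}\,dE=\int_{E>m}FGw\,dE-\lambda\int_{E<-m}FGw\,dE .$$
On $\mathcal K$ it represents the operator $C-\lambda(1-C)$. For nonreal $s$ it therefore has a symmetric reproducing kernel $\tilde k$. For real $E,z$,
$$\tilde k(E,z)=\langle e_E,(C-\lambda(1-C))^{-1}e_z\rangle=\int_0^\infty\frac{1+t}{t-\lambda}\,d\varrho_{E,z}(t).\tag{14}$$
Here $e_z\in\mathcal K$ represents evaluation at $z$, and $\varrho_{E,z}$ is the spectral measure of $C/(1-C)$ between $e_E$ and $e_z$.

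Since $a>0$, we may let $z\uparrow m$ in (8). This gives
$$\{F,G\}=\gamma(G)F(m)\qquad(F\in\mathcal D,\ G\in\mathcal N_1),$$
where $\gamma(G)=2\pi i\,\mathcal CG(m)$. Write $\gamma^\pm=\gamma(G^\pm)$. By (11),
$$\gamma^+G^-(m)-\gamma^-G^+(m)=2\pi i.\tag{15}$$
Thus
$$\Psi_s=(\gamma^+G^--\gamma^-G^+)/2\pi i$$
is the unique element of $\ker\gamma$ with $\Psi_s(m)=1$. For real $s$, (10) shows that $G^-=\overline{G^+}$ on the real axis. Then $\gamma^-=\overline{\gamma^+}$, and this number is nonzero by (15).

Locally in $s$, the space $\mathcal N_1$ has a holomorphic basis of the form $(E-z_l)k(E,z_l)$. In that basis $J$ and $\gamma$ are holomorphic. So $\Psi_s$ is holomorphic in $s$. The same holds for $G^\pm$ up to scalar factors, since these are determined by the eigenvectors of $J$.

The key observation is that, for nonreal $s$, the function
$$X=\tilde k(\cdot,z)-(E-m)k(\cdot,z)\in\mathcal P^{\sigma-1}$$
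satisfies $\{F,X\}=0$ for all $F\in\mathcal D$. Then also $[F,X]=\{(E-m)F,X\}=0$. Hence $X\in\ker\gamma$, that is, $X=\tilde k(m,z)\Psi_s$. Using this twice, together with symmetry, we obtain
$$\tilde k(E,z)=(E-m)k(E,z)+\Psi_s(E)(z-m)k(z,m)+\Psi_s(E)\Psi_s(z)\,\tilde k(m,m).\tag{16}$$
Everything on the right except $\tilde k(m,m)$ is holomorphic across real $s$.

For $\pm\operatorname{Im}s>0$, Lemma 7 gives $G^\mp\in\mathcal K$. So $G^\mp=\gamma^\mp\tilde k(\cdot,m)$ and $\tilde k(m,m)=G^\mp(m)/\gamma^\mp$. These expressions are continuous up to real $s$. By (15), their difference there is $2\pi i/|\gamma^+|^2$.

Stieltjes inversion in (14) now shows that $\varrho_{E,z}$ is absolutely continuous. With $t=e^{2\pi s}$,
$$d\varrho_{E,z}=\frac t{1+t}\,\Phi_s(E)\Phi_s(z)\,ds,\qquad \Phi_s=\frac{\sqrt{2\pi}}{|\gamma^+|}\,\Psi_s .$$
The vectors $e_z$ are total in $\mathcal K$, and $\Phi_s(m)>0$. Therefore $e_z\mapsto\sqrt{t/(1+t)}\,\Phi_s(z)$ extends to a unitary $\mathcal V_0:\mathcal K\to L^2(\mathbb R,ds)$. It turns $C$ into multiplication by $t/(1+t)$.

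For $F\in L^2((m,\infty),w\,dE)$ of bounded support,
$$C^{1/2}\mathcal V^*F=\iota^*F=\int_m^\infty F(z)e_z\,w(z)\,dz .$$
Hence $(\mathcal V_0\mathcal V^*F)(s)=\int_m^\infty\Phi_sFw\,dE$. Together with (7) and (10), this proves all the assertions of Theorem 2 for the functions $\psi_s=\sqrt w\,\Phi_s$. It remains to identify these functions.

## 5. The Painlevé equation

From now on $s$ is real.

### 5.1 Normal form

First, $k(m,-m)\ne0$. Otherwise $F=k(\cdot,m)/(E+m)$ would be a nonzero real element of $\mathcal P^{\sigma+1}$, and
$$0<\int(E^2-m^2)F^2v\,dE=[(E-m)F,\;k(\cdot,m)]=0 .$$

So $G_1=(E+m)k(E,-m)$ and $G_2=(E-m)k(E,m)$ form a real basis of $\mathcal N_1$. It satisfies $G(m)=(g_1,0)^T$ and $G(-m)=(0,g_2)^T$ with $g_1g_2\neq0$.

The matrix $J$ is real and traceless, with determinant one. After a unique real rescaling of $G_2$ it has the form (3), and this defines $u\in\mathbb R$. Since $G$ is entire, $A_\pm G(\pm m)=0$. With (9), this shows that $A_\pm$ have the form (3), for some real $U,W$. Put
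$$p_+=\operatorname{tr}JA_+=a\,\mathrm{sh}-U\mathrm{ch},\qquad p_-=\operatorname{tr}JA_-=W\mathrm{ch}-b\,\mathrm{sh}.$$
By (9), $p_++p_-=2s$, which says that $U-W=D(u)$.

The vector $\mathcal CG$ solves a system with residue $A_++a$ at $m$, and it has a finite limit there. That limit must be annihilated by $A_++a$, so $a\gamma(G_1)+U\gamma(G_2)=0$. Hence
$$\Psi_s=(aG_1+UG_2)/(ag_1).$$
Theorem 2 thus follows once we show that this $u$ satisfies (2) and is the unique solution in Theorem 1.

### 5.2 Dependence on the mass

Fix $R$ and let $x=2mR$ vary. As a bounded form on $\mathcal P^\sigma$, $[\cdot,\cdot]$ is smooth in $m>0$. To see this, split the integral at a large fixed $|E|$ and change variables affinely in the two bounded pieces. Hence $G,u,U,W$ are smooth in $m$. They are also continuous in $s$.

The weight $v$ is homogeneous in $(E,m)$. For $F\in\mathcal D$ and $t$ near $1$ we therefore have $\int F(E)\,G(tE;tm)\,v(E;m)\,dE=0$. Differentiating at $t=1$ shows that the components of $(m\partial_m+E\partial_E)G$ lie in $\mathcal N_2$. Modulo $\mathcal P^{\sigma-1}$, this vector equals $ERJG$.

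In the variables $\zeta=E/m$ and $x$, Lemma 6 now gives a matrix $\Gamma(x)$ such that
$$\partial_\zeta G=\Big(\frac x2J+\frac{A_+}{\zeta-1}+\frac{A_-}{\zeta+1}\Big)G,\qquad \dot G=\Big(\frac{x\zeta}2J+\Gamma\Big)G .$$
The conditions $G_2|_{\zeta=1}=0=G_1|_{\zeta=-1}$ give $\Gamma_{12}=\Gamma_{21}=\frac x2\mathrm{ch}$.

By Lemma 6, $G_1$ and $G_2$ are independent over the rational functions. Equality of mixed derivatives therefore yields
$$\dot J=[\Gamma-A_+-A_-,\,J],\qquad \dot A_\pm=[\Gamma\pm\tfrac x2J,\,A_\pm],$$
where the brackets here are commutators. The $(1,1)$ entry of the first equation gives $\dot u=U+W-x\,\mathrm{ch}$, which proves (2). The sum of its off-diagonal entries gives $\Gamma_{11}-\Gamma_{22}=\kappa-D\tanh u=D'$. The other two equations become
$$\dot U=(x\,\mathrm{sh}+D')U-ax\,\mathrm{ch},\qquad \dot W=(x\,\mathrm{sh}-D')W-bx\,\mathrm{ch}.\tag{17}$$
Adding them gives (1).

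### 5.3 The boundary condition

Since $a+b>-1$, the form $[\cdot,\cdot]$ is norm continuous and coercive down to $m=0$. The statements about bases in Lemma 6 hold there as well.

Choose a real $z_0\ne0$ with $k(0,z_0)\ne0$ at $m=0$. For small $m\ge0$ use the basis
$$G=\big((E-z_0)k(E,z_0),\ (E-m)k(E,m)\big)^T.$$
It is continuous at $m=0$, where $\det(G'(0),G(0))\neq0$. Its matrix $J$ converges to a real matrix $J_0$ with eigenvalues $\pm i$.

The following expression for $x\,\mathrm{sh}$ holds in the basis of Section 5.1 and does not depend on the basis. Hence
$$x\,\mathrm{sh}=2mR\,\frac{\det(JG(m),G(-m))}{\det(G(m),G(-m))}\ \longrightarrow\ R\,\frac{\det(J_0G(0),G(0))}{\det(G'(0),G(0))}=:c' .$$
We have $c'\ne0$, because $J_0$ has no real eigenvector. So $|u|+\log x$ has a finite limit as $\log x\to-\infty$, while (1) gives $\ddot u\to|c'|(c'-c)$. This forces $c'=c$ and proves existence in Theorem 1.

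### 5.4 An inequality

Return to the basis of Section 5.1. By (11), $k(E,z)=c_0\det(G(E),G(z))/(E-z)$ with $c_0$ real. As $E\to\infty$, equation (4) gives
$$k(E,E)=c_0R\big(\mathrm{ch}\,(G_1^2+G_2^2)+2\,\mathrm{sh}\,G_1G_2+o(|G|^2)\big),$$
so $c_0>0$. Evaluating (4) at $E=\pm m$ gives
$$k(m,m)=\frac{c_0g_1^2}{2m}\,\frac{x\,\mathrm{ch}-W}{1+a},\qquad k(-m,-m)=\frac{c_0g_2^2}{2m}\,\frac{x\,\mathrm{ch}-U}{1+b},\qquad k(m,-m)=\frac{c_0g_1g_2}{2m}.$$
Since $k$ is positive definite, $x\,\mathrm{ch}-U$ and $x\,\mathrm{ch}-W$ are positive, with product at least $(1+a)(1+b)$.

For any real solution of (1), put
$$y=\sinh u,\qquad V=x\cosh u-\dot u,\qquad Z=V^2-D^2+\kappa^2 .$$
For our solution we have just shown that
$$V>0,\qquad Z\ge(c+1)^2>\kappa^2.\tag{18}$$

For any solution, (1) gives $\dot V=(c+1)x\,\mathrm{ch}-xyV-DD'$. Also $yD+\mathrm{ch}\,D'=\kappa\,\mathrm{ch}$. Hence, wherever $V>0$,
$$\dot Z=2x\,\mathcal F(y,Z),\qquad \mathcal F=(c+1)Q-Zy+2s\kappa,\tag{19}$$
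$$Q=V\mathrm{ch}=\sqrt{(Z-\kappa^2)(1+y^2)+(\kappa y-2s)^2}.$$
If $Z\ge(c+1)^2$, then $Q^2$ is a positive quadratic in $y$ with leading coefficient $Z$. So $|\partial_yQ|<\sqrt Z$, and
$$\partial_y\mathcal F<0\qquad\text{for }Z\ge(c+1)^2.\tag{20}$$

### 5.5 Uniqueness

Let $u_1$ be our solution, and suppose that $u_2\ne u_1$ is another solution as in Theorem 1. Put $\phi=u_2-u_1$ and
$$\eta=V_2-\sqrt{V_1^2-D(u_1)^2+D(u_2)^2}.$$
The radicand is positive by (18). Where $V_2>0$, the function $\eta$ has the sign of $Z_2-Z_1$.

*Near infinity.* Fix $\delta>0$. For large $x$, (1) gives $\operatorname{sgn}(u)\,\ddot u\ge e^{2|u|}$ wherever $|u|\ge\delta$. At such a point $|u|$ must be decreasing, since otherwise $u$ would blow up at finite $x$. By the same inequality, $|u|$ cannot stay above $\delta$ forever.

So $u_i\to0$. Then $(xu_i')'=o(x)$, which gives $u_i'\to0$ and $V_i\sim x$. The difference satisfies $\phi''+\phi'/x=(1+o(1))\phi$ and tends to zero. By Poincaré's theorem, $\phi'/\phi\to-1$, and so $\eta\sim x\phi$. Thus $\phi$ and $\eta$ have a common sign $\varsigma$ for large $x$.

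*The sign persists.* Suppose $x_*$ is the largest zero of $\phi\eta$. There are three cases at $x_*$.

* If $\phi=\eta=0$, the two solutions have the same Cauchy data.
* If $\phi=0$ and $\varsigma\eta>0$, then $\varsigma\dot\phi=-\varsigma\eta<0$.
* If $\eta=0$ and $\varsigma\phi>0$, then $V_2>0$ and $Z_1=Z_2$. By (20), $\varsigma(\dot Z_2-\dot Z_1)<0$.

The first case contradicts $u_1\neq u_2$. The other two contradict the signs to the right of $x_*$. So $\varsigma\phi>0$ and $\varsigma\eta>0$ on all of $(0,\infty)$.

*Near zero.* The boundary condition and (1) give $\ddot u_i\to0$ and $\dot u_i\to-1$. Hence $V_i\to c+1$ and $Z_i\to(c+1)^2$. In this regime $\partial_Z\mathcal F\sim-y/2<0$. Together with (20), this shows that $\varsigma(Z_2-Z_1)$ is positive and decreasing for small $x$. It therefore cannot tend to zero as $x\downarrow0$, a contradiction.

This completes the proofs of Theorems 1 and 2. ∎

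## 6. High energy

**Lemma 8.** *As $|s|\to\infty$, $\sinh u_s(x)\sim\sqrt{2|s|/x}$, locally uniformly in $x>0$. As $s\to+\infty$, $U\to a/2$ and $W\sim x\,\mathrm{ch}$. As $s\to-\infty$, $W\to b/2$ and $U\sim x\,\mathrm{ch}$.*

*Proof.* Work on a compact $x$-interval, fix $\delta\in(0,1)$, and let $|s|$ be large.

*Upper bound.* We use the Keller–Osserman argument. Put $\phi=|u|+\frac12\log(x/8|s|)$. Both $|D|$ and $|D'|$ are at most $|\kappa|+2|s|/\mathrm{ch}$. So (1) gives $\ddot\phi\ge c_\delta|s|e^{2\phi}$, with $c_\delta>0$, wherever $\phi\ge\delta$. Starting from such a point, in a direction in which $\phi$ does not decrease, the solution would blow up within distance $O(|s|^{-1/2})$. Hence $x\,\mathrm{ch}^2\le(2+o(1))|s|$.

*Lower bound.* By (18), $V>|D|$, so
$$\dot y\le x(1+y^2)-|\kappa y-2s| .$$
Suppose $y(x_0)\le y_*:=(1-\delta)\sqrt{2|s|/x_0}$. On $[x_0,(1+\delta)x_0]$ we have $\dot y\le-\delta|s|$ whenever $|y|\le y_*$. So $y\le-y_*$ on the last two thirds of that interval.

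By (19), $\dot Z\ge-2xy(Z-\kappa^2)$. With (18), it follows that $V$ is exponentially large in $\sqrt{|s|}$ on the last third. Since $\dot u=x\,\mathrm{ch}-V$, this contradicts the upper bound. The first claim follows.

*The functions $U$ and $W$.* We now have $D'\sim-D\sim\operatorname{sgn}(s)\,x\,\mathrm{ch}$. For $s\to+\infty$, (17) reads
$$\dot U=2x\,\mathrm{ch}\,\big((1+o(1))U-a/2\big).$$
By the mean value theorem, $\dot u=O(\log s)$ at some point of $[2x,3x]$, and there $U=O(\sqrt s)$. Integrating backwards from that point gives $U(x)\to a/2$. Then $W=U-D\sim x\,\mathrm{ch}$. The case $s\to-\infty$ is the same, with the equation for $W$. ∎

Define the differential operators
$$T=\frac\pi R(R^2+\partial_E^2),\qquad K_0=\sqrt E\,T\sqrt E .$$
In the variable $t$ dual to $E$, the operator $T$ is multiplication by $\mu(t)$.

**Lemma 9.** *There are $E_0>m$ and a bounded function $\varpi$, with*
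$$\varpi(s)=m-(a-1)\sqrt{\frac m{Rs}}+o(s^{-1/2})\qquad(s\to+\infty),$$
*such that every $\xi\in C_c^\infty(E_0,\infty)$ lies in the domain of $K$ and*
$$\|K\xi-K_0\xi-\varpi(K/2\pi)\,T\xi\|\le \mathrm{const}\sum_{j=0}^2\|E^{-1}\xi^{(j)}\|.\tag{21}$$

*Proof.* Rewrite (4) for the components $(a,U)G$ and $(a,U)JG$, and multiply both by $\sqrt v$. The new coefficient matrix $\mathcal A$ is traceless. Its first row is
$$\mathcal A_{11}=\frac{a/2}{E-m}+\frac{n_1+b/2}{E+m},\qquad \mathcal A_{12}=R+\frac{n_2}{E+m},$$
where
$$(n_1,n_2)=\frac{(UW-ab)\,(a\,\mathrm{ch}-U\mathrm{sh},\ -U)}{(a^2+U^2)\,\mathrm{ch}-2aU\mathrm{sh}} .$$
The denominator is positive. By Lemma 8, $n_2$ is bounded for $s\in\mathbb R$. Also $n_1\sim x\,\mathrm{ch}$ as $s\to+\infty$, and $n_1=O(1)$ as $s\to-\infty$.

The first component $\phi$ is a multiple of $\sqrt{E-m}\,\psi_s$. It satisfies
$$\phi''=(\mathcal A_{11}'-\det\mathcal A)\,\phi+\frac{\mathcal A_{12}'}{\mathcal A_{12}}\,(\phi'-\mathcal A_{11}\phi),$$
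where
$$-\det\mathcal A=-R^2+\frac{Rp_+}{E-m}+\frac{Rp_-}{E+m}+\frac{UW-ab/2}{E^2-m^2}+\frac{a^2}{4(E-m)^2}+\frac{b^2}{4(E+m)^2}.$$

In the rest of this proof, $O(E^{-j})$ denotes a function that is holomorphic outside a fixed disc and bounded there by $\mathrm{const}\,|E|^{-j}$, uniformly in $s$. Then
$$\phi''+R^2\phi=\Big(\frac{2Rs}E+\frac{q(s)}{E^2}+(1+|s|)\,O(E^{-3})\Big)\phi+O(E^{-2})\,\phi',$$
with $q=\frac x2(p_+-p_-)+UW-n_1+O(1)$. The function $\sqrt E\,\psi_s$ satisfies an equation of the same form with the same $q$.

By Lemma 8, $q=O(1+|s|)$. As $s\to+\infty$ we have $p_+\sim\frac a2\mathrm{ch}$, and $p_-=2s-p_+$. Therefore
$$q(s)=-xs+(a-1)\sqrt{2xs}+o(\sqrt s).$$
Put $\varpi=-q/(2Rs)$ for $|s|\ge1$, and $\varpi=0$ otherwise. Solving for $s\psi_s$, after enlarging the disc, gives
$$2\pi s\,\psi_s=\Big(1+\frac{\varpi(s)}E+O(E^{-2})\Big)K_0\psi_s+O(E^{-1})\,\psi_s'+O(E^{-1})\,\psi_s .$$

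Let $E_0$ be four times the radius of the disc. Expand each $O$-term in powers of $1/E$, integrate against $\xi$, and move the derivatives onto $\xi$. Each term is a bounded function of $s$ times the $\mathcal U$-transform of a function independent of $s$. By Cauchy's estimates and the unitarity of $\mathcal U$, the series converge in $L^2(ds)$ and give (21). ∎

**Lemma 10.** *For $F\in\mathcal D$, the vector $\iota F$ lies in the domain of $K$, and $\|K\iota F\|$ is bounded by a Schwartz seminorm of $F$.*

*Proof.* The negative part of $K$ is dominated by $2\Delta^{1/2}$, and $\|\Delta^{1/2}\iota F\|=\|F\|_-$. For the positive part, split $\iota F$ by a smooth cutoff. Estimate (21) handles the piece supported in $E>E_0$. It remains to show that $\max(K,0)\,1_{E<2E_0}$ is bounded.

A unit vector in the spectral subspace $n\le K\le n+1$, $n\ge0$, has the form $\iota X$ with $\|X\|_-\le e^{-n/2}$ and $\|X\|_{\mathcal K}\le\sqrt2$. So $X$ is uniformly bounded on a large fixed disc, and exponentially small in $n$ on $[-m-2,-m-1]$. By the two-constants theorem, $|X|\le\mathrm{const}\,e^{-\delta n}$ on $[m,2E_0]$ for some $\delta>0$. Summing over $n$ proves the claim. ∎

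Fix $\theta\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$, and put $(S_\Lambda\eta)(E)=\theta(E/\Lambda)\,\eta(E-\Lambda)$.

**Lemma 11.** *Let $\eta\in\mathcal D$, let $\eta_\Lambda=\eta+O(1/\Lambda)$ in Schwartz space, and put $\xi=S_\Lambda\eta_\Lambda$. Then*
$$\langle\xi,(K-K_0)\xi\rangle=\Big\langle\eta,\Big(mT-(a-1)\sqrt{\frac{2\pi mT}{R\Lambda}}\Big)\eta\Big\rangle+o(\Lambda^{-1/2}).$$

*Proof.* For any Schwartz function $\varphi$, (21) bounds $\|\Lambda^{-1}KS_\Lambda\varphi-S_\Lambda T\varphi\|$ by $\Lambda^{-1}$ times a Schwartz seminorm of $\varphi$. Duhamel's formula then gives, for some $n$,
$$\|e^{i\tau K/\Lambda}S_\Lambda\varphi-S_\Lambda e^{i\tau T}\varphi\|\le\mathrm{const}\,(1+|\tau|)^n/\Lambda .$$
By Fourier inversion, for every $f\in C_c^\infty(\mathbb R)$,
$$f(K/\Lambda)\,S_\Lambda\varphi=S_\Lambda f(T)\varphi+O(1/\Lambda).\tag{22}$$

Since $\eta\in\mathcal D$, we can choose $f\in C_c^\infty(0,\infty)$ with $f(T)\eta=\eta$. By (21) and (22),
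$$(K-K_0)\xi=\varpi(K/2\pi)\,f(K/\Lambda)\,S_\Lambda T\eta+O(1/\Lambda).$$
The functions $\sqrt\Lambda\,\big(\varpi(\Lambda t/2\pi)-m\big)f(t)$ converge uniformly to $-(a-1)\sqrt{2\pi m/(Rt)}\,f(t)$. A second application of (22) finishes the proof. ∎

### Proof of Theorem 3

On radial profiles, the Fourier transform is a constant phase times the unitary Hankel transform
$$(\mathcal H_\nu\chi)(p)=\int\sqrt{pr}\,J_\nu(pr)\chi(r)\,dr .$$
This transform turns $r^2$ into $-\partial_p^2+(\nu^2-\frac14)p^{-2}$. Put $p=\sqrt{E^2-m^2}$. The unitary map $\chi\mapsto\sqrt{E/p}\,(\mathcal H_\nu\chi)(p)$ then turns $\mu$ into $T$ plus a differential operator with coefficients $O(E^{-2})$.

By Hankel's expansion of $J_\nu$, the image of $e^{\pm i\Lambda r}\chi$ under this map is $S_\Lambda\eta_\Lambda+O(\Lambda^{-\infty})$ in $L^2$. Here $\eta_\Lambda=\eta+O(1/\Lambda)$ in Schwartz space, and
$$\eta(z)=\frac{e^{\pm i\pi(2\nu+1)/4}}{\sqrt{2\pi}}\int\chi(r)e^{\mp izr}dr\ \in\mathcal D.\tag{23}$$
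For this $\eta$ we have $\langle\eta,T\eta\rangle=I_1$ and $\langle\eta,\sqrt{2\pi mT/R}\,\eta\rangle=I_2$. By Lemma 10, $K$ applied to our data grows at most polynomially in $\Lambda$. So the $O(\Lambda^{-\infty})$ remainders may be dropped from expectation values.

*Klein–Gordon.* We have $\langle g_\Lambda,Mg_\Lambda\rangle=\Lambda^{-1}\langle\xi,K\xi\rangle$ with $\xi=\sqrt{\Lambda/p}\;\mathcal H_\nu(e^{i\Lambda r}\chi)$. After dropping the remainder, $\xi$ is a packet as in Lemma 11, with profile (23). By the first paragraph,
$$\Lambda^{-1}\langle\xi,K_0\xi\rangle=I_1+O(\Lambda^{-2}).$$
Lemma 11 with $a-1=\nu$ gives (5).

*Dirac.* Let $\xi_\pm$ be the energy representatives of $P_\pm f$. By (7),
$$\langle f,Lf\rangle=\langle\xi_+,K\xi_+\rangle-\langle\xi_-,K\xi_-\rangle .$$
Use the angular basis $Y$, $(\boldsymbol\alpha\cdot\mathbf p/p)Y$. Up to a phase, the Fourier transform of $f_{\pm\Lambda}$ has radial components $2^{-1/2}(\mathcal H_\nu,\,-i\mathcal H_{\nu+1})(e^{\pm i\Lambda r}\chi)$, and
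$$h=\begin{pmatrix}\epsilon m&p\\p&-\epsilon m\end{pmatrix}.$$
The unit eigenvectors of $h$ are $2^{-1/2}(1,\pm1)+O(1/p)$, with derivatives $O(p^{-2})$. On the pair $(\xi_+,\xi_-)$, the operator $L_{\rm loc}$ is therefore $\operatorname{diag}(K_0,-K_0)$ plus a differential operator with coefficients $O(1/E)$.

By (23), for $f_{\pm\Lambda}$ the component $\xi_\pm$ is a packet with limiting profile $\eta$, while $\xi_\mp$ has limiting profile zero. In the partial wave of $\xi_\pm$ we have $a-1=\nu+(1\mp\epsilon)/2$. Lemma 11 gives (6). ∎

## 7. Proof of Corollary 4

**(1)** By Lemma 10 and the kernel theorem, the radial forms have distribution kernels on $(0,R)^2$. If such a kernel were supported on the diagonal, its expectation value in $e^{i\Lambda r}\chi$ would be a polynomial in $\Lambda$. For $\chi\neq0$, the expression (5) converges without being constant. The expression (6) has different finite limits at $+\infty$ and $-\infty$. So neither is a polynomial. Since $L_{\rm loc}$ is local, the claim follows.

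**(2)** The coefficients of $\Lambda^{-1}$ and $\Lambda^{-3/2}$ in (5) determine $m$ and $\nu$.

**(3)** We use the standard expansion of a pseudodifferential operator on an oscillating function [Sh, §18]. It involves only $\mathbf p$-derivatives of the symbol, so it may be applied with $\mathbf x$ frozen. For $A$ of order $n$ and test functions $g$ supported in a fixed compact subset of $B\setminus\{0\}$, it gives on that set
$$e^{-i\Lambda r}A(e^{i\Lambda r}g)=\sum_{|\gamma|\le N}q_\gamma(\mathbf x,\Lambda)\,\partial^\gamma g+O(\Lambda^{-2}),\qquad q_\gamma=O(\Lambda^{n-\rho|\gamma|}).$$
Here $N$ and the $q_\gamma$ do not depend on $g$.

Suppose $M=A$. Average $\langle g_\Lambda,Ag_\Lambda\rangle$ over an orthonormal basis of harmonics of degree $\ell$. This replaces the differential operator above by its $O(d)$-average. That average is a polynomial of degree at most $N/2$ in the spherical Laplacian, with radial operators as coefficients.

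The eigenvalue of the spherical Laplacian is $(d/2-1)^2-\nu^2$. So, up to $O(\Lambda^{-2})$, the averaged expectation is a polynomial in $\nu^2$ of degree at most $N/2$. By (5), $\nu$ is then a pointwise limit of such polynomials on the infinite set $\{\ell+d/2-1:\ell\ge0\}$. Hence $\nu$ equals a polynomial in $\nu^2$ on that set, which is impossible.

Now suppose $L-L_{\rm loc}=A$ with $n=0$. The terms with $\gamma\ne0$ are $o(\Lambda^{-1/2})$. Average over an orthonormal basis of the spinors $Y$ of degree $\ell$ with $\epsilon=1$. By the addition theorem for spherical monogenics [DSS], the average of $YY^\dagger$ is a constant multiple of $1+\beta$, independent of $\ell$. So the averaged expectation is independent of $\ell$ up to $o(\Lambda^{-1/2})$. This contradicts (6). ∎
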